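\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amscd}
\usepackage[T1]{fontenc}

\newcommand{\bS}{\boldsymbol{\Sigma}^0}
\newcommand{\bP}{\boldsymbol{\Pi}^0}
\newcommand{\bD}{\boldsymbol{\Delta}^0}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\lh}{\operatorname{lh}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tle}{\trianglelefteq}
\newcommand{\tlt}{\vartriangleleft}
\newcommand{\cantor}{2^\omega}
\newcommand{\btree}{2^{<\omega}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem*{claim}{Claim}
\newtheorem*{remark}{Remark}

\title[The Solecki dichotomy at all Borel levels]{The Solecki dichotomy at all Borel levels and the Decomposability Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

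\begin{document}

\begin{abstract}
For each countable ordinal $\eta\ge2$ we exhibit a function $P_\eta$ such that every function with analytic graph either splits into countably many pieces, each $\bS_\beta$-measurable for some $\beta<\eta$, or contains a topological copy of $P_\eta$. The case $\eta=2$ is the Solecki dichotomy in the form due to Pawlikowski and Sabok. By the same method we prove the Decomposability Conjecture in ZFC, at all finite and transfinite levels.
\end{abstract}

\maketitle

\section{Introduction}

Lusin's problem of splitting a Borel function into countably many continuous ones has a negative answer, and the obstruction is known exactly. It is the function $P$ of \cite{CMPS}, the natural bijection from $(\omega+1)^\omega$ onto $\omega^\omega$. We find the obstruction when continuity is replaced by any level of Borel measurability.

Fix a countable ordinal $\eta\ge2$. Call a function \emph{$\eta$-decomposable} if its domain is a countable union of sets, on each of which the function is $\bS_\beta$-measurable for some $1\le\beta<\eta$. So $2$-decomposable functions are the countable unions of continuous functions, and $(\alpha+2)$-decomposable real functions are the countable unions of functions of Baire class $\alpha$.

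Let $N$ be the set of all nonempty sequences
$$a=\langle(\beta_0,n_0),\dots,(\beta_k,n_k)\rangle,\qquad \eta>\beta_0>\dots>\beta_k\ge0,\quad n_i<\omega.$$
The \emph{rank} of $a$ is $\rk a=\beta_k$, and its \emph{children} are its one-term extensions in $N$. Let $L$ be the set of sequences of rank $0$. For $z\in2^L$ let $P_\eta(z)\in2^N$ be the unique extension of $z$ in which a sequence of positive rank has value $1$ exactly when all its children have value $0$.

\begin{theorem}\label{main}
Let $X$ and $Y$ be separable metrizable spaces, with $X$ analytic, and let $f:X\to Y$ have analytic graph. Then exactly one of the following holds:
\begin{itemize}
\item $f$ is $\eta$-decomposable,
\item there are topological embeddings $\varphi:2^L\to X$ and $\psi:\ran P_\eta\to Y$ which make this diagram commute:
\end{itemize}
$$
\begin{CD}
\ran P_\eta @>\psi>> Y\\
@AA{P_\eta}A @AA{f}A\\
2^L @>\varphi>> X
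\end{CD}
$$
\end{theorem}

Theorem \ref{main} says nothing about the Borel class of the pieces. The Decomposability Conjecture predicts this class, and our second result confirms it. We write $f^{-1}\bS_\mu\subseteq\bS_\nu$ if the preimage of every $\bS_\mu$ subset of $Y$ is $\bS_\nu$ in $X$.

\begin{theorem}\label{dec}
Let $X$ and $Y$ be separable metrizable spaces, with $X$ analytic. For $f:X\to Y$ and $1\le\xi\le\zeta<\omega_1$ the following are equivalent:
\begin{itemize}
\item[(a)] $f^{-1}\bS_{1+\xi}\subseteq\bS_{1+\zeta}$,
\item[(b)] $X=\bigcup_{i<\omega}X_i$, where $X_i$ is $\bP_{\beta_i}$ in $X$ for some $\beta_i<1+\zeta$, and $f$ is $\bS_{1+\gamma_i}$-measurable on $X_i$ for some $\gamma_i$ with $\gamma_i+\xi\le\zeta$.
\end{itemize}
In particular, for $2\le m\le n<\omega$ we have $f^{-1}\bS_m\subseteq\bS_n$ if and only if $X$ is a countable union of relatively $\bP_{n-1}$ sets on which $f$ is $\bS_{n-m+1}$-measurable.
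\end{theorem}

For $\eta=2$, with $P$ in place of $P_2$, Theorem \ref{main} is due to Solecki \cite{Sol} for Baire class 1 functions, to Zapletal \cite{Zap} for Borel functions on $\omega^\omega$, and to Pawlikowski and Sabok \cite{PS1,PS2} in general. Solecki's theorem embeds $P$ in $P_2$, so our statement contains theirs. For higher levels, Marks and Montalb\'an have announced that a Borel function $f:\omega^\omega\to\omega^\omega$ is either $(1+\alpha)$-decomposable, or the $\alpha$-th Turing jump has the form $h\circ f\circ e$ with $e$ and $h$ partial continuous; see \cite[Theorem 4.2]{Lutz}. Lutz \cite{Lutz} proves a weaker form of this. Theorem \ref{main} replaces such reductions by topological embeddings, and it allows analytic domains and spaces of any dimension.

The case $m=n=2$ of Theorem \ref{dec} is the theorem of Jayne and Rogers \cite{JR}. The case $n=3$ was proved by Semmes \cite{Sem} for the Baire space, and by Ding, Kihara, Semmes and Zhao \cite{DKSZ} for Polish domains. Following \cite{PS2,MR,Kih}, Gregoriades, Kihara and Ng \cite{GKN} obtained the decomposition for all $m\le n$ with $\bD_{n+1}$ pieces, reduced the conjecture to the case $m=2$, and formulated a transfinite version. Day and Marks \cite{DM} have announced a proof for the finite levels which assumes projective determinacy. We know that work only from its announcements.

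Our proofs use effective descriptive set theory but no determinacy. They rest on true stages \cite{Ash,DSR,Mon,DGHT}, which Day and Marks were the first to apply to the conjecture. Combining true stages with Louveau's topologies, as in Lemma \ref{extend}, is an idea from \cite{DSR} and \cite{Lec}. The counting in Lemma \ref{count} has models in \cite[Lemma 2]{PS1} and \cite[Lemma 4.3.6]{Sem}; see also \cite[Section 3]{DKSZ}. The main new step is Lemma \ref{sep}. It lets us remove the preimage of an open set from all the sets built so far, and still place the next set inside that preimage.

\section{Notation}

We regard $X$ and $Y$ as subsets of the Hilbert cube $H=[0,1]^\omega$, with a metric bounded by $1$. A \emph{basic set} is a product of nonempty relatively open intervals of $[0,1]$ with rational endpoints, almost all equal to $[0,1]$. The letters $O,U,V$, with or without indices, are reserved for basic sets. The closure of $V$ is $\overline V$.

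For $s,t\in\btree$ we write $s\subset t$ if $s$ is a proper initial segment of $t$. The length of $s$ is $\lh s$, and $[s]=\{z\in\cantor:s\subset z\}$. If $s\ne\emptyset$, then $s^-$ is its initial segment of length $\lh s-1$. We identify $2^L$ with $\cantor$, and $\bP_0$ means clopen.

The lightface classes $\Sigma^1_1,\Pi^1_1,\Delta^1_1$ are relative to a fixed parameter, which makes $\eta$ recursive and the graph of $f$ a $\Sigma^1_1$ set. Thus $X$, $f^{-1}(V)$ and $X\setminus f^{-1}(V)$ are $\Sigma^1_1$, uniformly in $V$. We use \cite{Mos} for background, together with three known results.

\begin{fact}[Louveau \cite{Lou}]\label{louveau}
Let $1\le\beta\le\eta$ and let $A,B\subseteq H$ be $\Sigma^1_1$. If some $\bP_\beta$ set contains $A$ and misses $B$, then some $\bP_\beta$ set with a $\Delta^1_1$ code does so.
\end{fact}

A $\bP_\beta$ set with a $\Delta^1_1$ code is $\Delta^1_1$. If $\beta>1$, its complement is a union of $\bP_\gamma$ sets with $\Delta^1_1$ codes, where $1\le\gamma<\beta$.

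\begin{fact}[first reflection, see \cite{HMS}]\label{reflect}
Let $\Phi$ be a property of subsets of $H$ such that $\{n:\Phi(R_n)\}$ is $\Pi^1_1$ for every $\Sigma^1_1$ set $R\subseteq\omega\times H$. Then every $\Sigma^1_1$ set with $\Phi$ is contained in a $\Delta^1_1$ set with $\Phi$. Consequently the union of all $\Sigma^1_1$ sets with $\Phi$ is $\Pi^1_1$.
\end{fact}

\begin{fact}[the Choquet property, see \cite{HKL}]\label{choquet}
Let two players alternately choose the terms of a decreasing sequence of nonempty $\Sigma^1_1$ subsets of $H$. The second player has a strategy which makes the intersection nonempty.
\end{fact}

Let $T_1$ be the usual topology of $H$. For $2\le\beta\le\eta$ let $T_\beta$ be generated by the $\Sigma^1_1$ sets which are $\bP_\gamma$ for some $1\le\gamma<\beta$. These topologies increase with $\beta$. Write $\cl_\beta$ for the closure in $T_\beta$, and put $\cl_0A=H$ for every $A$.

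For $a\in N$ let $F_a=\{z:P_\eta(z)(a)=1\}$. If $\rk a>0$, the complement of $F_a$ is the union of the $F_b$ over the children $b$ of $a$. For $1\le\beta\le\eta$ let $\tau_\beta$ be the topology on $\cantor$ generated by the usual one and the sets $F_a$ with $\rk a<\beta$. Then $\tau_1$ is the usual topology, the sets $F_a$ of rank $\beta$ are $\tau_\beta$-closed, and $P_\eta$ is a homeomorphism of $(\cantor,\tau_\eta)$ onto its range.

\section{The dichotomy}

This section proves Theorem \ref{main}. The first lemma collects standard consequences of Fact \ref{louveau}.

\begin{lemma}\label{closure}
Let $1\le\beta<\eta$ and let $A\subseteq H$ be $\Sigma^1_1$.
\begin{enumerate}
\item $T_\beta$-closed sets are $\bP_\beta$, and $\bP_\beta$ sets with $\Delta^1_1$ codes are $T_\beta$-closed.
\item $\cl_\beta A$ is $\Sigma^1_1$, uniformly in $\beta$ and an index of $A$. In particular it is $T_{\beta+1}$-open.
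\item The statement ``$f$ is $\bS_\beta$-measurable on $A\cap X$'' is $\Pi^1_1$ in $\beta$ and an index of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The topology $T_\beta$ has a countable base of $\bS_\beta$ sets. The second assertion follows from the sentence after Fact \ref{louveau}.

(2) We have $x\notin\cl_\beta A$ if and only if some $\bP_\beta$ set with a $\Delta^1_1$ code contains $A$ but not $x$. One direction is (1). For the other, apply Fact \ref{louveau} to $A$ and a $\Sigma^1_1$ neighbourhood of $x$ from the base of $T_\beta$ which misses $A$. The condition is $\Pi^1_1$ by Kleene's theorem on quantification over $\Delta^1_1$ reals.

(3) By (1) and Fact \ref{louveau}, the statement says that for every $V$ the set $A\cap f^{-1}(V)$ misses $\cl_\beta\big((A\cap X)\setminus f^{-1}(V)\big)$. Now use (2).
\end{proof}

The next lemma shows that the two alternatives of Theorem \ref{main} exclude each other. Its last part is a diagonal argument in the manner of \cite{CMPS}.

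\begin{lemma}\label{univ}\mbox{}
\begin{enumerate}
\item Every $\bS_\eta$-measurable $g:\cantor\to\cantor$ equals $h\circ P_\eta\circ e$, where $e:\cantor\to\cantor$ is continuous and $h$ is continuous on $\ran(P_\eta\circ e)$.
\item Some $\tau_\eta$-open set is not $\bP_\eta$.
\item $P_\eta$ is not $\eta$-decomposable.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose a $\bP_{\rk a}$ set $G_a\subseteq\cantor$ is given for each $a\in N$ of length one. Extend this family to all of $N$ so that, for $\rk a>0$, the complement of $G_a$ is the union of the $G_b$ over the children $b$ of $a$, with $G_b\in\bP_{\rk b}$. This is possible because $a$ has infinitely many children of each smaller rank, and $G_b$ may be empty. For $a\in L$ put $e(z)(a)=1$ if and only if $z\in G_a$. Then $e$ is continuous, and $e^{-1}(F_a)=G_a$ for all $a$, by induction on the rank.

For (1), choose the given sets so that each $g^{-1}[s]$ is a union of some of them. Each $g^{-1}[s]$ is then the preimage of an open set under $P_\eta\circ e$, which yields $h$. For (2), choose them so that their union is not $\bP_\eta$. The union of the corresponding sets $F_a$ is as required.

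For (3), suppose that $\cantor=\bigcup_nZ_n$ and $P_\eta$ is $\bS_{\beta_n}$-measurable on $Z_n$, with $\beta_n<\eta$. Let $W_n\subseteq\cantor\times\cantor$ be a universal $\bS_{\beta_n}$ set, and let $z\mapsto\langle z_n:n<\omega\rangle$ be a homeomorphism of $\cantor$ onto $(\cantor)^\omega$. Put $g(z)(n)=1$ if and only if $(z_n,z)\notin W_n$. The function $g$ is $\bS_\eta$-measurable. With $e$ from (1), it is $\bS_{\beta_n}$-measurable on $e^{-1}(Z_n)$. So there is $c_n$ such that on this set $g(z)(n)=1$ is equivalent to $(c_n,z)\in W_n$. The point $z$ with $z_n=c_n$ for all $n$ lies in no $e^{-1}(Z_n)$, a contradiction.
\end{proof}

\subsection{True stages}\label{stages}

We give a version of the construction in \cite{DSR,Mon,DGHT} which is fitted to the topologies $\tau_\beta$. A \emph{tree order} is a partial order $\tle$ on $\btree$, contained in $\subseteq$ and with least element $\emptyset$, such that $r\tle t$, $s\tle t$ and $r\subseteq s$ imply $r\tle s$. Fix an injection $w:\eta\to\omega$ with $w(0)=0$.

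In the next lemma $\hgt_\beta(s)$ is the number of strict $\tle_\beta$-predecessors of $s$. We say that $s$ is \emph{$\beta$-true for $z$} if $z\in[s]_\beta$.

\begin{lemma}\label{true}
There are tree orders $\tle_\beta$ and sets $[s]_\beta\subseteq\cantor$, for $1\le\beta\le\eta$, which decrease with $\beta$, are intersections at limit $\beta$, start with $\subseteq$ and $[s]$, and satisfy:
\begin{enumerate}
\item for every $z$, the sequences $\beta$-true for $z$ form an infinite $\tle_\beta$-chain closed under $\tle_\beta$-predecessors,
\item the sets $[s]_\beta$ form a base of $\tau_\beta$,
\item if $r\tle_\beta s\tle_\beta t$ and $r\tle_{\beta+1}t$, then $r\tle_{\beta+1}s$,
\item if $\hgt_{\beta+1}(s)\le w(\beta)$, then $[s]_{\beta+1}=[s]_\beta$, and $s\tle_\beta t$ implies $s\tle_{\beta+1}t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that (1) gives $[t]_\beta\subseteq[s]_\beta$ whenever $s\tle_\beta t$.

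\smallskip\noindent\textbf{Successor step.} List the sets $F_a$ of rank $\beta$ as $F_0,F_1,\dots$ and put
$$R(s)=\{n:[s]_\beta\cap F_n=\emptyset\},\qquad R(z)=\{n:z\notin F_n\}.$$
The sets $R(s)$ increase along $\tle_\beta$. Since each $F_n$ is $\tau_\beta$-closed, $R(z)$ is the union of the $R(s)$ over the $s$ which are $\beta$-true for $z$. By recursion on $\lh t$ define
$$s\tlt_{\beta+1}t\iff s\tlt_\beta t\ \text{ and }\ R(s)\cap m(s)=R(t)\cap m(s),$$
where $m(s)=\max(0,\hgt_{\beta+1}(s)-w(\beta))$ is viewed as the set of smaller integers. Let
$$[s]_{\beta+1}=\{z\in[s]_\beta:R(s)\cap m(s)=R(z)\cap m(s)\}.$$
Clause (4) is immediate, and (3) holds because $R$ is increasing. Transitivity follows by induction on $\lh t$: if $r\tlt_{\beta+1}s\tlt_{\beta+1}t$, then $m(r)\le m(s)$ by the inductive hypothesis, so $R(r),R(s),R(t)$ agree below $m(r)$. Together with (3), this shows that $\tle_{\beta+1}$ is a tree order.

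Fix $z$. Predecessors of $(\beta+1)$-true sequences are $(\beta+1)$-true, since $m$ is nondecreasing along $\tle_{\beta+1}$. If $r$ is $(\beta+1)$-true and $t\supset r$ is $\beta$-true, then $R(r)\subseteq R(t)\subseteq R(z)$, so $r\tlt_{\beta+1}t$. In particular the $(\beta+1)$-true sequences form a chain.

Suppose that this chain has a finite size $k$. Take a $\beta$-true $t$, longer than all its members, with $R(t)\cap k=R(z)\cap k$. Then $\hgt_{\beta+1}(t)\ge k$, so there is $t'\tle_{\beta+1}t$ of height $k$. As $m(t')\le k$, the sets $R(t'),R(t),R(z)$ agree below $m(t')$. So $t'$ is $(\beta+1)$-true and the chain has more than $k$ members. This contradiction proves (1).

The set
$$[s]_{\beta+1}=[s]_\beta\cap\bigcap\{F_n:n<m(s),\ n\notin R(s)\}$$
is $\tau_{\beta+1}$-open. Along the chain for $z$ we have $m(s)\to\infty$. So these sets eventually lie inside any given $[r]_\beta$ or $F_n$ containing $z$. This proves (2).

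\smallskip\noindent\textbf{Limit step.} At a limit $\lambda$ take intersections. Given $k$, choose $\beta<\lambda$ such that $w(\gamma)\ge k$ for $\beta\le\gamma<\lambda$. Heights decrease with the level, so by (4) and induction $[s]_\lambda=[s]_\beta$ whenever $\hgt_\beta(s)\le k$. Hence every $z$ has more than $k$ sequences which are $\lambda$-true for it. Taking $k=\lh s$, we also see that $[s]_\lambda$ is $\tau_\lambda$-open. The rest of (1) and (2) is inherited from the levels below $\lambda$.
\end{proof}

\subsection{Levels}

For $s\subset t$ let $\delta(s,t)$ be the largest $\beta\le\eta$ with $s\tle_\beta t$, and put
$$\ell(s,t)=\max\{\beta<\delta(s,t):w(\beta)\le\lh s\}.$$
The set on the right is finite and contains $0$, and $\ell(s,t)<\eta$. For $u\ne\emptyset$ let $u^*$ be the immediate $\tle_\eta$-predecessor of $u$.

\begin{lemma}\label{chain}
For $u\ne\emptyset$ there are $u^-=t_0\supset t_1\supset\dots\supset t_k=u^*$ such that
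\begin{enumerate}
\item $\ell(t_i,u)<\min\big(\ell(t_{i+1},t_i),\ell(t_{i+1},u)\big)$ for $i<k$,
\item if $s\subset u$ is none of $t_0,\dots,t_k$, and $t_i$ is the shortest of them extending $s$, then $\ell(s,u)\le\min\big(\ell(s,t_i),\ell(t_i,u)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
List by decreasing length those $t\subset u$ for which $\delta(t,u)>\delta(s,u)$ whenever $t\subset s\subset u$. The list starts with $u^-$ and ends with $u^*$. Put $\beta_i=\delta(t_i,u)$. If $i<k$ and $t_{i+1}\subset s\subset u$, then $\delta(s,u)\le\beta_i$.

(1) Write $\beta=\beta_i$. We have $t_{i+1}\tle_\beta t_i\tle_\beta u$ and $t_{i+1}\tle_{\beta+1}u$, so $t_{i+1}\tlt_{\beta+1}t_i$ by Lemma \ref{true}(3). Let $t\tle_{\beta+1}t_i$ be an immediate $\tle_{\beta+1}$-successor of $t_{i+1}$. Then $t\tle_\beta u$ holds and $t\tle_{\beta+1}u$ fails. By Lemma \ref{true}(4), $\hgt_{\beta+1}(t)>w(\beta)$, and therefore $\lh t_{i+1}\ge w(\beta)$. So both $\ell(t_{i+1},t_i)$ and $\ell(t_{i+1},u)$ are at least $\beta$, whereas $\ell(t_i,u)<\beta$.

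(2) We have $\delta(s,u)\le\delta(t_i,u)$ and $\lh s<\lh t_i$, so $\ell(s,u)\le\ell(t_i,u)$. As $\tle_{\delta(s,u)}$ is a tree order, we also have $\delta(s,u)\le\delta(s,t_i)$, so $\ell(s,u)\le\ell(s,t_i)$.
\end{proof}

\subsection{Systems}\label{systems}

Let $S\subseteq\btree$ be finite and closed under initial segments. A \emph{system} on $S$ is a family $\langle A_s:s\in S\rangle$ of nonempty $\Sigma^1_1$ subsets of $X$ such that
$$A_t\subseteq\cl_{\ell(s,t)}A_s\qquad\text{whenever }s\subset t\in S.$$
In this subsection and the next, fix a system on $S$ and a sequence $u\notin S$ with $u^-\in S$. Put
$$C=\bigcap_{s\subset u}\cl_{\ell(s,u)}A_s.$$
Any nonempty $\Sigma^1_1$ subset of $C\cap X$ can be added to the system as $A_u$.

\begin{lemma}\label{extend}
If $A_{u^-}\subseteq O$, then $A_{u^*}\cap O\cap C\ne\emptyset$.
\end{lemma}

\begin{proof}
Take $t_0,\dots,t_k$ from Lemma \ref{chain}. The ordinals $\gamma_i=\ell(t_i,u)$ increase with $i$. Put
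$$G_i=O\cap\bigcap_{j<i}\cl_{\gamma_j}A_{t_j}.$$
We show by induction that $G_i$ meets $A_{t_i}$. This is clear for $i=0$. For $i<k$, a point of $G_i\cap A_{t_i}$ lies in $G_{i+1}$. It also lies in $\cl_{\gamma_i+1}A_{t_{i+1}}$, because $\ell(t_{i+1},t_i)>\gamma_i$. By Lemma \ref{closure}(2) the set $G_{i+1}$ is $T_{\gamma_i+1}$-open, so it meets $A_{t_{i+1}}$.

Let $x\in G_k\cap A_{u^*}$. Then $x\in\cl_{\gamma_i}A_{t_i}$ for every $i\le k$. For the remaining $s\subset u$, Lemma \ref{chain}(2) gives $i$ with $A_{t_i}\subseteq\cl_{\ell(s,u)}A_s$ and $\ell(s,u)\le\gamma_i$. Hence $x\in\cl_{\gamma_i}A_{t_i}\subseteq\cl_{\ell(s,u)}A_s$. So $x\in C$.
\end{proof}

\subsection{Pruning}\label{pruning}

Given $V$, we remove $f^{-1}(V)$ from the system and then restore the inclusions. By recursion on $t\in S$ define
$$A_t^V=\big(A_t\setminus f^{-1}(V)\big)\cap\bigcap_{s\subset t}\cl_{\ell(s,t)}A_s^V,$$
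and put
$$C^V=\bigcap_{s\subset u}\cl_{\ell(s,u)}A_s^V.$$
These sets shrink as $V$ grows. By Lemma \ref{closure}(2) they are $\Sigma^1_1$, uniformly in $V$. The family $\langle A^V_s:s\in S\rangle$ is a system provided that its members are nonempty. Let $\theta<\eta$ be the largest of $1$ and the ordinals $\ell(s,u)$ for $s\subset u$. Each $C^V$ is $T_\theta$-closed.

\begin{lemma}\label{count}
There is $k<\omega$ such that for all pairwise disjoint $V_0,\dots,V_k$ we have $C=\bigcup_{i\le k}C^{V_i}$ and $A_s=\bigcup_{i\le k}A_s^{V_i}$ for each $s\in S$.
\end{lemma}

\begin{proof}
Call a family of sets $D^V\subseteq D$ \emph{$k$-good for $D$} if $D=\bigcup_{i\le k}D^{V_i}$ for all pairwise disjoint $V_0,\dots,V_k$. Equivalently, each point of $D$ is outside $D^V$ for at most $k$ members $V$ of any disjoint collection.

The family $A_t\setminus f^{-1}(V)$ is $1$-good for $A_t$. If $D^V$ is $k$-good for $D$, then $\cl_\beta D^V$ is $k$-good for $\cl_\beta D$, since closure commutes with finite unions. The intersection of a $k$-good family for $D$ and a $k'$-good family for $D'$ is $(k+k')$-good for $D\cap D'$. Now use induction on $t$ and the equality $A_t=A_t\cap\bigcap_{s\subset t}\cl_{\ell(s,t)}A_s$.
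\end{proof}

We want to choose $V$ so that $C^V$ still meets $f^{-1}(V)$. The next lemma says that $f$ is simple wherever this cannot be done.

\begin{lemma}\label{sep}
There is a finite set $E\subseteq H$ with the following property. If $x\in C\cap X$, $f(x)\notin E$ and $\varepsilon>0$, then there are $U\ni f(x)$ with $\diam U\le\varepsilon$ and a $T_\theta$-closed $\Sigma^1_1$ set $D\ni x$ such that
\begin{enumerate}
\item $\langle A_s^V:s\in S\rangle$ is a system for every $V\subseteq U$,
\item $f$ is $\bS_\theta$-measurable on the set
$$Z=\{y\in D\cap f^{-1}(U): y\notin C^V\text{ whenever }f(y)\in V\subseteq U\}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $s\in S$ pick $x_s\in A_s$ and let
$$E_s=\{p\in H:x_s\notin A_s^V\text{ for all }V\ni p\}.$$
Finitely many distinct points have pairwise disjoint neighbourhoods, so $E_s$ is finite by Lemma \ref{count}. Put $E=\bigcup_{s\in S}E_s$. If $f(x)\notin E$, then every sufficiently small $U\ni f(x)$ satisfies $x_s\in A_s^U$ for all $s$. This gives (1).

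We can also choose $U$ so small that
\begin{equation}\tag{$*$}
x\in C^V\cup C^{V'}\quad\text{whenever }V,V'\subseteq U\text{ and }\overline V\cap\overline{V'}=\emptyset.
\end{equation}
Otherwise every neighbourhood of $f(x)$ would contain some $V$ with $f(x)\notin\overline V$ and $x\notin C^V$. Passing each time to a neighbourhood which misses the sets already found, we would get infinitely many pairwise disjoint $V$ with $x\notin C^V$. This contradicts Lemma \ref{count}.

Let $D$ be the intersection of the sets $C^V\cup C^{V'}$ over all pairs as in $(*)$. These pairs form a recursive set, so $D$ is $\Sigma^1_1$. It is $T_\theta$-closed and contains $x$. For (2) it suffices to show that for open $G\subseteq H$
$$Z\cap f^{-1}(G)=Z\setminus\bigcap\{C^V:V\subseteq U,\ \overline V\subseteq G\},$$
since the intersection on the right is $\bP_\theta$.

Let $y\in Z$. If $f(y)\in G$, take $V\subseteq U$ with $f(y)\in V$ and $\overline V\subseteq G$. Then $y\notin C^V$. Conversely, let $y\notin C^V$, where $V\subseteq U$ and $\overline V\subseteq G$. If $f(y)\notin G$, there is $V'\subseteq U$ with $f(y)\in V'$ and $\overline V\cap\overline{V'}=\emptyset$. Then $y\notin C^V\cup C^{V'}$, which contradicts $y\in D$.
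\end{proof}

\subsection{The kernel}

For the rest of this section assume that $f$ is not $\eta$-decomposable. Let $\Phi(A)$ say that $f$ is $\bS_\beta$-measurable on $A\cap X$ for some $1\le\beta<\eta$. Let $K$ be the set of points of $X$ which belong to no $\Sigma^1_1$ set with $\Phi$. By Lemma \ref{closure}(3) and Fact \ref{reflect}, $K$ is $\Sigma^1_1$. It is nonempty, because there are only countably many $\Sigma^1_1$ sets.

No nonempty $\Sigma^1_1$ set $A\subseteq K$ has $\Phi$. In particular $f[A]$ is infinite for every such $A$, since otherwise $f$ would be constant on a nonempty set of the form $A\cap f^{-1}(V)$.

\subsection{Construction of $\varphi$ and $\psi$}\label{maps}

Enumerate $\btree$ by length, and lexicographically within each length. Let $\#u$ be the position of $u$, so that $\#\emptyset=0$. Fix a strategy as in Fact \ref{choquet}.

We shall build systems $\langle A^n_s:\#s\le n\rangle$ with $A^{n+1}_s\subseteq A^n_s$, nonempty $\Sigma^1_1$ sets $B_u$, and basic sets $O_u,V_u$. From now on $A_u$ stands for $A_u^{\#u}$. We start with $B_\emptyset=K$ and $O_\emptyset=V_\emptyset=H$, and let $A_\emptyset$ be the reply of the strategy to $K$. For $\#u=n>0$ we require:
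\begin{itemize}
\item[(i)] $A_u\subseteq B_u\subseteq O_u\subseteq O_{u^-}$ and $\diam O_u\le2^{-n}$,
\item[(ii)] $B_u\subseteq A^{n-1}_{u^*}$,
\item[(iii)] $A_u$ is the reply of the strategy to the moves $\langle B_s:s\tle_\eta u\rangle$,
\item[(iv)] $f[A_u]\subseteq V_u$, $\diam V_u\le2^{-n}$, and $f[A^n_s]\cap V_u=\emptyset$ for $\#s<n$.
\end{itemize}

We first show how this gives the embeddings. For $z\in\cantor$ let $\emptyset=s_0\tlt_\eta s_1\tlt_\eta\cdots$ be the sequences $\eta$-true for $z$, so that $s_{j+1}^*=s_j$. By (i)--(iii) the set $\bigcap_jA_{s_j}$ consists of a single point of $X$. Call it $\varphi(z)$. Since $\varphi(z)\in O_s$ for all $s\subset z$, the map $\varphi$ is continuous in the usual topology.

\begin{claim}
$f(\varphi(z))\in V_u$ if and only if $z\in[u]_\eta$.
\end{claim}

\begin{proof}
If $u$ is $\eta$-true for $z$, then $\varphi(z)\in A_u$ and (iv) applies. Otherwise put $n=\#u$ and find $j$ with $\#s_j<n<\#s_{j+1}$. By (ii),
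$$\varphi(z)\in A_{s_{j+1}}\subseteq A^{\#s_{j+1}-1}_{s_j}\subseteq A^n_{s_j}.$$
So $f(\varphi(z))\notin V_u$ by (iv).
\end{proof}

The sets $[u]_\eta$ form a base of the Hausdorff topology $\tau_\eta$. So the Claim shows that $f\circ\varphi$ is injective and maps $\tau_\eta$-open sets to relatively open subsets of its range. It is also $\tau_\eta$-continuous, because $\diam V_{s_j}\to0$. Hence $\psi=f\circ\varphi\circ P_\eta^{-1}$ is a topological embedding of $\ran P_\eta$ into $Y$. Finally, $\varphi$ is a continuous injection on a compact space, so it is an embedding too.

\subsection{Construction of the systems}\label{induction}

Step $0$ was described above.

\smallskip\noindent\textbf{Step $n-1\to n$.} Let $\#u=n$. We apply Subsections \ref{systems} and \ref{pruning} to $u$ and the system $\langle A^{n-1}_s:\#s<n\rangle$. By (i) and Lemma \ref{extend},
$$A=A^{n-1}_{u^*}\cap O_{u^-}\cap C$$
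is a nonempty $\Sigma^1_1$ set. By (ii) it is contained in $K$, so there is $x\in A$ with $f(x)\notin E$. Take $U$, $D$ and $Z$ from Lemma \ref{sep} for $x$ and $\varepsilon=2^{-n}$.

The set $A\cap D\cap f^{-1}(U)$ is a $\Sigma^1_1$ subset of $K$ containing $x$. It does not have $\Phi$, so it is not contained in $Z$. Hence there are $y\in A$ and $V\subseteq U$ with $y\in C^V\cap f^{-1}(V)$.

Put $V_u=V$ and $A^n_s=(A^{n-1}_s)^V$ for $\#s<n$. Choose $O_u\subseteq O_{u^-}$ containing $y$, of diameter at most $2^{-n}$. Let
$$B_u=A\cap O_u\cap C^V\cap f^{-1}(V).$$
As $B_u\subseteq A_{u^*}$, this is a legal move, and we define $A_u$ by (iii). The new family is a system, by Lemma \ref{sep}(1) and the inclusion $A_u\subseteq C^V$. Conditions (i)--(iv) hold by construction. This proves Theorem \ref{main}. \qed

\begin{remark}
The construction used only one property of the sets $F_a$: they form a countable family in which the sets of rank $\beta$ are $\tau_\beta$-closed. The lightface $\Pi^0_\beta$ sets also have this property. Hence the $\alpha$-th Turing jump on $\cantor$ embeds topologically in every $f$ as in Theorem \ref{main} which is not $(1+\alpha)$-decomposable.

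Some definability assumption on $f$ is needed in ZFC. A function on $\cantor$ which is Borel on no set of size continuum satisfies neither alternative.
\end{remark}

\section{The Decomposability Conjecture}

We begin with the case $\xi=1$ of Theorem \ref{dec}.

\begin{lemma}\label{two}
Let $\eta\ge2$ and suppose that $f^{-1}\bS_2\subseteq\bS_\eta$. Then $X$ is a countable union of sets $M$ such that, for some $1\le\beta<\eta$ depending on $M$, the set $M$ is $\bP_\beta$ in $X$ and $f$ is $\bS_\beta$-measurable on $M$.
\end{lemma}

The function $f$ is Borel, so its graph is analytic and Subsections \ref{stages}--\ref{pruning} apply to it. Suppose that the conclusion of the lemma fails. We shall find a closed set whose preimage is not $\bS_\eta$.

\subsection{A second kernel}

Let $\Psi(A)$ say that $f$ is $\bS_\beta$-measurable on $X\cap\cl_\beta A$ for some $1\le\beta<\eta$. Let $K$ now be the set of points of $X$ which belong to no $\Sigma^1_1$ set with $\Psi$. By Lemma \ref{closure} and Fact \ref{reflect}, $K$ is $\Sigma^1_1$. By our supposition it is nonempty.

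\begin{claim}
Let $1\le\beta<\eta$, let $D$ be a $T_\beta$-closed $\Sigma^1_1$ set, and let $Q\subseteq H$ be a basic set or a $\Delta^1_1$ singleton. If $f$ is $\bS_\beta$-measurable on $D\cap f^{-1}(Q)$, then this set misses $K$.
\end{claim}

\begin{proof}
Both $f^{-1}(Q)$ and $X\setminus f^{-1}(Q)$ are $\Sigma^1_1$, and the first is $\bS_\eta$ in $X$. By Fact \ref{louveau}, each $x\in D\cap f^{-1}(Q)$ lies in a $\bP_\gamma$ set $B$ with a $\Delta^1_1$ code such that $B\cap X\subseteq f^{-1}(Q)$ and $1\le\gamma<\eta$. Put $\gamma'=\max(\beta,\gamma)$. Then $D\cap B$ is $\Sigma^1_1$ and $T_{\gamma'}$-closed, and $f$ is $\bS_{\gamma'}$-measurable on $D\cap B\cap X$. So $D\cap B$ has $\Psi$, and $x\notin K$.
\end{proof}

Again $f[A]$ is infinite for every nonempty $\Sigma^1_1$ set $A\subseteq K$. Otherwise some $Q=f[A]\cap V$ would be a $\Sigma^1_1$ singleton, hence a $\Delta^1_1$ singleton, and the Claim with $D=H$ would give a contradiction.

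\subsection{Construction of the closed set}

By Lemma \ref{univ}(2), fix a $\tau_\eta$-open set $W$ which is not $\bP_\eta$. Call $u$ \emph{inner} if $[u]_\eta\subseteq W$, and \emph{outer} otherwise. The sequence $\emptyset$ is outer, and $\tle_\eta$-successors of inner sequences are inner. Call $u$ \emph{critical} if $u$ is inner and $u^*$ is outer. If $z\in W$, then exactly one sequence $\eta$-true for $z$ is critical. If $z\notin W$, then all sequences $\eta$-true for $z$ are outer.

We repeat the construction of Subsection \ref{maps}, starting from the new set $K$, with three changes:
\begin{itemize}
\item (ii) is required only if $u$ is not critical,
\item in (iii), if $u$ is inner, only the inner $s$ are used, so that each critical sequence starts a new run of the game,
\item $V_u$ is defined, and (iv) is required, only if $u$ is critical.
\end{itemize}
Note that $A_u\subseteq K$ for outer $u$.

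\smallskip\noindent\textbf{Step $n-1\to n$.} Let $\#u=n$. As before, $A=A^{n-1}_{u^*}\cap O_{u^-}\cap C$ is a nonempty $\Sigma^1_1$ set.

\smallskip\noindent\textbf{Case 1.} Suppose that $u$ is not critical. Put $A^n_s=A^{n-1}_s$ for $\#s<n$. Choose $O_u\subseteq O_{u^-}$ meeting $A$, of diameter at most $2^{-n}$, and let $B_u=A\cap O_u$.

\smallskip\noindent\textbf{Case 2.} Suppose that $u$ is critical. Then $A\subseteq K$, so there is $x\in A$ with $f(x)\notin E$. Take $U$, $D$ and $Z$ from Lemma \ref{sep} for $x$ and $\varepsilon=2^{-n}$. Choose $O\ni x$ with $\overline O\subseteq O_{u^-}$. The set $D\cap\overline O$ is $\Sigma^1_1$ and $T_\theta$-closed, and $D\cap\overline O\cap f^{-1}(U)$ contains the point $x$ of $K$. By the last Claim, $D\cap\overline O\cap f^{-1}(U)$ is not contained in $Z$. Hence there are $y\in O_{u^-}$ and $V\subseteq U$ with $y\in C^V\cap f^{-1}(V)$. Define $V_u$, $O_u$ and the sets $A^n_s$ as in Subsection \ref{induction}, and let
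$$B_u=O_u\cap C^V\cap f^{-1}(V).$$

In both cases define $A_u$ by (iii). The new family is a system and the requirements hold.

\begin{proof}[Proof of Lemma \ref{two}]
Let $s_0,s_1,\dots$ be the sequences $\eta$-true for $z$. If $z\notin W$, the sets $A_{s_j}$ are the replies in a single run of the game. If $z\in W$, the same holds from the critical $s_j$ onwards. In either case the run has exactly one point $\varphi(z)\in X$ in its intersection. Again $\varphi(z)\in O_s$ for all $s\subset z$, so $\varphi$ is continuous.

Let $G$ be the union of the $V_u$ over all critical $u$. If $z\in W$ and $s_j$ is critical, then $f(\varphi(z))\in V_{s_j}\subseteq G$. Suppose that $z\notin W$ and $u$ is critical, with $\#u=n$. Then $u$ is none of the $s_j$, so $\#s_j<n<\#s_{j+1}$ for some $j$. Since (ii) holds for $s_{j+1}$, we have $\varphi(z)\in A^n_{s_j}$, and (iv) gives $f(\varphi(z))\notin V_u$. Therefore
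$$\cantor\setminus W=\varphi^{-1}\big(f^{-1}(Y\setminus G)\big).$$
The set $Y\setminus G$ is closed in $Y$, so the right side is $\bS_\eta$. This contradicts the choice of $W$.
\end{proof}

\subsection{The general case}

The passage from $\xi=1$ to larger $\xi$ follows the plan of \cite{GKN}, with Theorem \ref{main} in place of the Shore--Slaman join theorem.

\begin{proof}[Proof of Theorem \ref{dec}]
By induction on $\xi$, a $\bS_{1+\gamma}$-measurable function pulls $\bS_{1+\xi}$ sets back to $\bS_{1+\gamma+\xi}$ sets. So (b) implies (a).

Assume (a). Then $f$ is Borel, so its graph is analytic. Let $\alpha\ge1$ be the least ordinal with $\alpha+\xi>\zeta$.

\begin{claim}
$f$ is $(1+\alpha)$-decomposable.
\end{claim}

\begin{proof}[Proof of Claim]
Every $\bS_{1+\alpha+\rho}$ set $B\subseteq\cantor$ equals $g^{-1}(B')$, where $g:\cantor\to\cantor$ is $\bS_{1+\alpha}$-measurable and $B'$ is $\bS_{1+\rho}$. We see this by induction on $\rho$. If $\rho=0$, write $B$ as a countable union of sets of classes $\bP_\beta$ with $\beta<1+\alpha$, and let $g$ record membership in these sets. If $\rho>0$, write $B$ as a union of complements of $\bS_{1+\alpha+\rho_n}$ sets with $\rho_n<\rho$, and let $g$ be the product of the corresponding maps.

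Apply this with $\rho=\xi$ to a set $B$ which is not $\bS_{1+\zeta}$. If the Claim fails, Theorem \ref{main} and Lemma \ref{univ}(1), for $\eta=1+\alpha$, give
$$g=h\circ P_{1+\alpha}\circ e=(h\circ\psi^{-1})\circ f\circ(\varphi\circ e).$$
The map $h\circ\psi^{-1}$ is continuous on a subspace of $Y$. So the preimage of $B'$ under it is the trace on that subspace of a $\bS_{1+\xi}$ set $B''\subseteq Y$. Then $B=(\varphi\circ e)^{-1}(f^{-1}(B''))$ is $\bS_{1+\zeta}$ by (a), a contradiction.
\end{proof}

So $X$ is covered by countably many sets $Z$ on which $f$ is $\bS_{1+\gamma}$-measurable for some $\gamma<\alpha$, and then $\gamma+\xi\le\zeta$. By Lemma \ref{two} for $\eta=1+\zeta$, it is also covered by countably many relatively $\bP_\beta$ sets $M$ on which $f$ is $\bS_\beta$-measurable, with $\beta<1+\zeta$. It remains to include each $M\cap Z$ in a relatively $\bP_\beta$ set $M'\subseteq M$ on which $f$ is $\bS_{1+\gamma}$-measurable.

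If $\beta\le1+\gamma$, take $M'=M$. Otherwise choose $\bS_{1+\gamma}$ sets $G_V\subseteq H$ with $G_V\cap Z=f^{-1}(V)\cap Z$. Let $M'$ be the set of $x\in M$ such that for all $V$
$$f(x)\in V\Rightarrow x\in G_V\qquad\text{and}\qquad x\in G_V\Rightarrow f(x)\in\overline V.$$
Then $M\cap Z\subseteq M'$. The sets $G_V$ are $\bD_\beta$ and $f$ is $\bS_\beta$-measurable on $M$, so $M'$ is $\bP_\beta$ in $M$, and hence in $X$. Finally, for open $G\subseteq H$ we have
$$M'\cap f^{-1}(G)=M'\cap\bigcup\{G_V:\overline V\subseteq G\},$$
so $f$ is $\bS_{1+\gamma}$-measurable on $M'$.
\end{proof}

\end{document}
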